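# Broadcast scheduling has approximation threshold Θ(log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, the approximability of average flow time in pull-based broadcast scheduling with $n$ pages. We give a randomized algorithm with expected average flow time at most $(1+\varepsilon)\mathrm{OPT}+O(\varepsilon^{-1}\log n)$. We also prove that it is NP-hard to distinguish $\mathrm{OPT}\le5$ from $\mathrm{OPT}\ge c\log n$. The previous bounds on the approximation ratio were $\tilde O(\log^{3/2}n)$ and $\Omega(\log^{1/2-\varepsilon}n)$. Along the way we show that it is NP-hard to decide whether three permutations of $m$ elements have discrepancy at most $2$ or $\Omega(\log m)$. This gap is also tight.

## 1. Introduction

A server holds $n\ge2$ pages and can transmit one page in each slot $t=1,2,\dots$. The input is a list of requests, with repetitions allowed. Request $\rho$ asks for page $p_\rho$ at an integer time $r_\rho\ge0$. It is served by the first transmission of $p_\rho$ in a slot $t>r_\rho$, and its *flow time* is $F_\rho=t-r_\rho$. One transmission can serve many requests. Let OPT be the minimum average flow time.

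The standard relaxation has horizon $T=\max_\rho r_\rho+n$ and nonnegative variables $x_{pt},y_{\rho t}$ for $1\le t\le T$. It minimizes the average of $f_\rho=\sum_{t>r_\rho}(t-r_\rho)y_{\rho t}$ subject to
$$\sum_p x_{pt}\le1,\qquad y_{\rho t}\le x_{p_\rho t},\qquad \sum_{t>r_\rho}y_{\rho t}=1. \tag{LP}$$
An optimal schedule clears all outstanding requests in any $n$ slots without new arrivals. Longer stretches without arrivals can therefore be shortened, and we may assume that $T$ is polynomial in the input size.

### Previous results

The problem is NP-hard [8], and early algorithms needed a faster server [12]. Without extra speed, the following bounds were known.

| Reference | Approximation ratio | Hardness |
|---|---|---|
| Bansal, Charikar, Khanna, Naor [2] | $O(\sqrt n)$ | |
| Bansal, Coppersmith, Sviridenko [4] | $O(\log^2n/\log\log n)$ | |
| Bansal, Charikar, Krishnaswamy, Li [3] | $\tilde O(\log^{3/2}n)$ | $\Omega(\log^{1/2-\varepsilon}n)$ |
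| **This paper** | $O(\log n)$ | $\Omega(\log n)$ |

The paper [3] also shows that (LP) has integrality gap $\Omega(\log n)$. For the *maximum* flow time, Im and Sviridenko [11] gave a PTAS by reducing the congestion of $\alpha$-point rounding. The same congestion is the obstacle for average flow time.

### New results

**Theorem 1.** Given a feasible solution of (LP) and $\varepsilon\in(0,1]$, one can sample in expected polynomial time a schedule in which every request satisfies
$$\mathbb E F_\rho\le(1+\varepsilon)f_\rho+O(\varepsilon^{-1}\log n).$$

Since $f_\rho\ge1$, this is an $O(\log n)$-approximation, even if requests have weights. Together with [3], it shows that the integrality gap of (LP) is $\Theta(\log n)$.

**Theorem 2.** There is a constant $c>0$ such that it is NP-hard to distinguish $\mathrm{OPT}\le5$ from $\mathrm{OPT}\ge c\log n$. The same holds for the maximum weighted flow time $\max_\rho w_\rho F_\rho$.

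Thus, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the best ratio for average flow time achievable in randomized polynomial time is $\Theta(\log n)$. Theorem 2 also shows that the PTAS of [11] has no weighted analogue unless $\mathrm P=\mathrm{NP}$.

Given permutations of a set $V$, the *discrepancy* of a coloring $\chi:V\to\{\pm1\}$ is the largest value of $|\chi(P)|=|\sum_{v\in P}\chi(v)|$ over all prefixes $P$ of the permutations.

**Theorem 3.** Given three permutations of a set $V$ of even size $m$, it is NP-hard to distinguish the following cases.

* Some coloring with $\chi(V)=0$ has discrepancy at most $2$.
* Every coloring has discrepancy greater than $(\log_2 m)/2000$.

This matches the $O(\log m)$ algorithm of Bohus [6].

### Ideas

As in [4, 3], we split the fractional transmissions of each page into blocks and round each block by a single shift. A block may have to contain about $\log n$ transmissions. This leads to the discrepancy of $\log n$ permutations, and hence to the bound $\log^{3/2}n$ of [3].

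We go further by discarding transmissions. Suppose that the gaps between successive transmissions of a page vary by a factor of about $2^\kappa$ near a given transmission. Then discarding it with probability about $2^{-\kappa}$ costs little. The freed capacity erases old backlog, so such transmissions need to be balanced only in windows containing $2^{O(\kappa)}\operatorname{polylog}n$ of them. A block has only $O(\kappa^{-1}\log n)$ such transmissions. Their discrepancy in a window is therefore about $\sqrt{\kappa\log n}$, which sums to $O(\log n)$ over $\kappa=1,2,4,\dots,O(\log n)$.

For hardness, we represent a Boolean variable by many elements with average color $\theta$. Low discrepancy forces their prefix sums to stay close to $\theta t$. A binary tree shows that this is impossible unless $\theta$ is close to $\pm1$. The reduction does not use the PCP theorem.

### Conventions

We write $\log$ for $\log_2$. An interval is a finite set of consecutive integers.

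A *tentative schedule* may place several transmissions in one slot. Let $N(I)$ be the number it places in the interval $I$. Its *FIFO schedule* performs them in order of their tentative slots, each as early as possible but not before its tentative slot. If a transmission with tentative slot $t$ is performed in slot $t'$, then
$$t'\le a-1+N([a,t])\quad\text{for some }a\le t. \tag{1}$$
To see this, take the least $a$ such that all slots of $[a,t']$ are busy. Every transmission performed in those slots has its tentative slot in $[a,t]$.

## 2. Balancing many short lists

Let $V$ be a finite set of variables. A *list* is a nonempty finite sequence of entries $(v,s)\in V\times\{\pm1\}$ in which successive entries of the same variable have opposite signs. For a set $\Pi$ of entries and $x\in\mathbb R^V$, write $x(\Pi)=\sum_{(v,s)\in\Pi}sx_v$.

The bounds in the next lemma do not depend on the number of lists or variables.

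**Lemma 4.** Suppose each list $W$ in a finite family has parameters $g_W\ge1$ and $M_W\ge\max(2,|W|)$, and that every variable $v$ satisfies
$$\sum_W\frac{\#\{\text{entries of }v\text{ in }W\}}{g_W}\le1. \tag{2}$$
In expected polynomial time one can sample $\chi\in\{\pm1\}^V$, with the same distribution as $-\chi$, such that for every $W$ the quantity $Z_W=\max\{|\chi(\Pi)|:\Pi\text{ a prefix of }W\}$ satisfies
$$Z_W\le21g_W\log M_W\ \text{ always},\qquad \mathbb E\exp\Big(\frac{Z_W}{64\sqrt{g_W}}\Big)\le3M_W^2 .$$

The proof runs Bohus's argument [6] with separate phases for each list, and uses the random steps and martingale method of [5, 1]. We need the following case of a theorem of Bansal and Garg [5], restated in [1, §2].

> For every subspace $E\subseteq\mathbb R^k$ of dimension at least $k/2$, there is a positive semidefinite matrix $U$ with range in $E$, trace $1$, and $U\preceq4\operatorname{diag}(U)$.

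Such a matrix is found by semidefinite programming. As usual, we ignore the solver's exponentially small numerical error.

**Proof of Lemma 4.** Let $K\ge2$ bound both the number of variables and the total number of entries. We run a walk $x\in[-1,1]^V$ from $0$. A variable and its entries are *alive* while $|x_v|<1-1/K$.

*The walk.* Suppose a phase of list $W$ begins with $m\ge1$ alive entries. Divide these entries, in order, into *segments* of exactly $\lceil4g_W\rceil$ entries and a shorter leftover. The phase ends when at most $m/2$ entries of $W$ are alive. A new phase then begins if any remain. So $W$ has at most $1+\log M_W\le2\log M_W$ phases.

Before each step, the number of current segments of $W$ is at most its number of alive entries divided by $2g_W$. By (2), the total number of current segments is at most half the number of alive variables.

Apply the quoted theorem to the space of vectors $\Delta$ on the alive variables that satisfy $\Delta(\Sigma)=0$ for every current segment $\Sigma$. Add $\Delta=K^{-2}U^{1/2}\xi$ to $x$, where $\xi$ is a uniformly random sign vector. Then $\|\Delta\|_1\le1/K$, so the walk stays in the cube. Each step increases $\|x\|_2^2$ by $K^{-4}$ in expectation, so the expected number of steps is at most $K^5$.

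When no variable is alive, put $\chi_v=\operatorname{sign}x_v$. This changes each prefix sum by at most $1$. Finally multiply $\chi$ by a random sign, which does not change any $Z_W$.

*The worst-case bound.* Fix a prefix $\Pi$ of $W$, and write $g=g_W$ and $M=M_W$. The entries of $\Pi$ that are alive at the start of a phase form whole segments and a remainder of at most $5g$ entries. The entries of any one variable in the remainder alternate in sign. Hence, throughout the phase,
$$\Delta(\Pi)=\langle a,\Delta\rangle$$
for a fixed $a\in\{0,\pm1\}^V$ with at most $5g$ nonzero coordinates. After the last phase we take $a=0$. A phase changes $x(\Pi)$ by at most $10g$, so $|\chi(\Pi)|\le20g\log M+1\le21g\log M$.

*The exponential moment.* Let $\lambda=\pm1/(64\sqrt g)$. For a step from $x$ to $x+\Delta$, put
$$y=\lambda\langle a,\Delta\rangle-32\lambda^2\sum_va_v^2\big((x_v+\Delta_v)^2-x_v^2\big)=\langle b,\Delta\rangle-Q,$$
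where $b_v=\lambda a_v-64\lambda^2a_v^2x_v$ and $Q=32\lambda^2\sum_va_v^2\Delta_v^2$. We have $|b_v|\le2|\lambda a_v|$. Conditionally on the past, therefore,
$$\mathbb E\langle b,\Delta\rangle^2\le4\sum_vb_v^2\,\mathbb E\Delta_v^2\le\tfrac12\mathbb EQ .$$
Also $|\langle b,\Delta\rangle|\le1$ and $0\le Q\le1$. Since $\Delta$ is symmetric,
$$\mathbb Ee^y=\mathbb E\big[\cosh\langle b,\Delta\rangle\,e^{-Q}\big]\le\mathbb E\big[(1+\langle b,\Delta\rangle^2)(1-Q/2)\big]\le1 .$$
By Fatou's lemma, the sum $Y$ of $y$ over all steps satisfies $\mathbb Ee^Y\le1$. The differences of squares telescope within each phase, so at the end
$$Y\ge\lambda x(\Pi)-32\lambda^2\cdot5g\cdot2\log M\ge\lambda x(\Pi)-\ln M .$$
Using both signs of $\lambda$ gives $\mathbb Ee^{|\lambda\chi(\Pi)|}\le2e^{1/64}M\le3M$. Now sum over the at most $M$ nonempty prefixes. ∎

## 3. The halving lemma

Fix an integer $H\ge2$ and put $L=\lceil\log H\rceil$. In this section and the next, a *sequence* is a finite multiset $S$ of slots. Its members are called *tokens*. For an integer $r$, let $t\le t'$ be the first two tokens strictly after $r$, with missing tokens equal to $\infty$. Define
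$$d_S(r)=\min(H,t-r),\qquad \bar d_S(r)=\tfrac12\big(\min(H,t-r)+\min(H,t'-r)\big).$$
These are the waiting times, capped at $H$, when a token counts as a whole transmission and as half a transmission, respectively.

**Lemma 5.** Given sequences $S_1,\dots,S_k$ and an integer $B\ge2$, one can sample subsequences $S'_s\subseteq S_s$ in expected polynomial time with the following properties. Write
$$\operatorname{exc}(I)=\sum_s\big(|S'_s\cap I|-\tfrac12|S_s\cap I|\big).$$

**(a)** For all $s$ and $r$, we have $\mathbb E\,d_{S'_s}(r)\le(1+16/B)\,\bar d_{S_s}(r)$.

**(b)** For every fixed nonempty set $P$ of at most $2BL$ integers,
$$\mathbb E\max\{\operatorname{exc}(I):I\text{ an interval meeting }P\}=O(BL).$$

### Construction

**Blocks.** Consider one sequence $t_1\le\dots\le t_m$, and set $t_{m+1}=\infty$. Put
$$\gamma_i=\min(H,\,1+t_{i+1}-t_i)\in[1,H].$$
Call an index $i<m$ *cheap* if $\gamma_{i+1}\le2\gamma_i$. Number the cheap indices consecutively and choose a uniformly random residue modulo $B$. Cut the sequence between tokens $i$ and $i+1$ whenever $i$ is cheap and its number has this residue. The pieces are *blocks*. Each cheap index is cut with probability $1/B$, and two consecutive indices are never both cut.

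**Classes.** Let $\mu_i=|\log(\gamma_{i+1}/\gamma_i)|\le L$ for $1\le i<m$, and let $\mu_i=0$ otherwise. Give token $i$ the weight
$$w_i=1+\mu_{i-2}+\mu_{i-1}+\mu_i+\mu_{i+1}\le5L .$$

A block has at most $B-1$ cheap indices in its interior, and these split it into at most $B$ runs. Along a run, $\gamma_i$ more than doubles at every step. A run therefore has at most $L+1$ tokens, and the $\mu_i$ inside it sum to at most $L$.

The weights in a block involve these $\mu_i$, those at its interior cheap indices, and four more at its ends. Each occurs at most four times. So the total weight of a block is at most
$$B(L+1)+4(2B+3)L\le18BL .$$

Pair off consecutive tokens of each block from the left. The last token may be single. Give the tokens of each pair or singleton the *class* $\kappa$, defined as the least power of two that is at least each of their weights. Then $w_i\le\kappa(i)\le10L$, and every block satisfies
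$$\sum_{i\in\text{block}}\kappa(i)\le4\cdot18BL=72BL=:\Lambda. \tag{3}$$

**Windows.** For each class $\kappa$, put
$$g_\kappa=\Lambda/\kappa\ge1,\qquad M_\kappa=(4\cdot2^\kappa\Lambda^2)^2,\qquad D_\kappa=\lceil21g_\kappa\log M_\kappa\rceil .$$
Since $D_\kappa\le22\Lambda\sqrt{M_\kappa}$ and $\Lambda\ge72B$, we have
$$12D_\kappa/M_\kappa\le2^{-\kappa}/B. \tag{4}$$

Sort the class-$\kappa$ tokens of all sequences by time, breaking ties consistently with the order in each sequence. Divide this order into consecutive *windows* of $M_\kappa$ tokens. The last window may be shorter. Call a window *full* if it has $M_\kappa$ tokens.

**Selection.** Introduce one variable for each block, and regard token $i$ of block $v$ as the entry $(v,(-1)^i)$. Because classes were assigned in pairs, the class-$\kappa$ tokens of a block alternate in sign. Each window is therefore a list. With parameters $g_\kappa$ and $M_\kappa$, condition (2) follows from (3).

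Sample $\chi$ by Lemma 4, and *select* token $i$ of block $v$ if $(-1)^i\chi_v=1$. Each token is selected with probability $1/2$. Any three consecutive tokens of a sequence include two adjacent tokens of one block. Hence
$$\text{among any three consecutive tokens of a sequence, at least one is selected.} \tag{5}$$

**Discarding.** A full window of class $\kappa$ always has at least $(M_\kappa-D_\kappa)/2\ge M_\kappa/4$ selected tokens. Discard a uniformly random set of $3D_\kappa$ of them, independently for each full window. Let $S'_s$ consist of the selected tokens of $S_s$ that are not discarded.

Condition on the cuts and on $\chi$. By (4), every set $J$ of selected tokens satisfies
$$\Pr[\text{all of }J\text{ is discarded}]\le\prod_{h\in J}\frac{2^{-w_h}}B. \tag{6}$$

### Proof of (a)

Fix a sequence $S$ and a time $r$. If no token follows $r$, the claim is trivial. Otherwise let token $i$ be the first after $r$, and put $a_j=\min(H,t_j-r)$ for $j\ge i$. Then $a_{j+1}-a_j\le\gamma_j$ and $\gamma_i\le a_{i+1}\le2\bar d_S(r)$. Moreover,
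$$d_{S'}(r)=a_i+\sum_{j=i}^m(a_{j+1}-a_j)\,\mathbf 1[\text{none of the tokens }i,\dots,j\text{ is in }S'].$$
Let $J_j$ be the set of selected tokens among $i,\dots,j$. We split the sum according to whether $J_j$ is empty.

*Terms with $J_j=\emptyset$.* By (5), these have $j\le i+1$. The term $j=i$ contributes $(a_{i+1}-a_i)/2$ in expectation, which together with $a_i$ gives $\bar d_S(r)$. The term $j=i+1$ requires a cut at $i$. Such a cut has probability at most $1/B$ and implies $\gamma_{i+1}\le2\gamma_i$. So this term contributes at most $2\gamma_i/B$.

*Terms with $J_j\ne\emptyset$.* Condition on the cuts and on $\chi$. For $i\le u<j$, the set $[u-1,u+2]\cap[i,j]$ either has at least three members or equals $[i,j]$. In both cases it contains some $h\in J_j$, and then $\mu_u$ is a summand of $w_h$. Consequently
$$\gamma_j\le\gamma_i\,2^{\mu_i+\dots+\mu_{j-1}}\le\gamma_i\prod_{h\in J_j}2^{w_h}.$$
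By (6), term $j$ has conditional expectation at most $\gamma_iB^{-|J_j|}$. By (5), each value of $|J_j|$ occurs for at most three $j$. These terms therefore contribute at most $3\gamma_i/(B-1)\le6\gamma_i/B$.

Altogether, $\mathbb E\,d_{S'}(r)\le\bar d_S(r)+8\gamma_i/B\le(1+16/B)\bar d_S(r)$.

### Proof of (b)

Condition on the cuts, which determine the windows. The *excess* of a set of tokens is the number of them that are kept, minus half its size. A contiguous part $R$ of a window $W$ of class $\kappa$ has excess at most $\chi(R)/2\le Z_W\le D_\kappa$. Because of the discards, an entire full window has excess at most $-2D_\kappa$.

Let the interval $I$ contain $z\in P$. The class-$\kappa$ tokens in $I$ form a contiguous range of the sorted order. There are two cases for a nonempty range.

* The range meets at least three windows. Then it contains a full window between its two end windows, and its excess is at most $0$.
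* The range meets at most two windows. It contains the last class-$\kappa$ token before $z$ or the first one at or after $z$. So its windows belong to a set of at most four windows determined by $z$.

Thus there is a fixed set $\mathcal W_\kappa$ of at most $4|P|$ windows such that class $\kappa$ contributes at most $2\max_{W\in\mathcal W_\kappa}Z_W$ to $\operatorname{exc}(I)$, for every $I$ meeting $P$. By Jensen's inequality and Lemma 4,
$$\mathbb E\max_{W\in\mathcal W_\kappa}Z_W\le64\sqrt{g_\kappa}\,\ln\big(12|P|M_\kappa^2\big)=O\Big(\sqrt{\Lambda/\kappa}\,(\kappa+\log\Lambda)\Big).$$
Summing over the powers of two $\kappa\le10L$ gives $O(\sqrt{\Lambda L}+\sqrt\Lambda\log\Lambda)=O(\Lambda)=O(BL)$. ∎

## 4. Proof of Theorem 1

We represent the LP solution by many $\alpha$-point schedules for each page and then halve repeatedly, in the manner of [13].

Put $H=2n^2$, $L=\lceil\log H\rceil$ and $B=\lceil56/\varepsilon\rceil$. Let $q$ be the power of two in $[4n^2,8n^2)$.

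**Discretization.** Set $x_{pt}=y_{\rho t}=0$ for $t>T$. For $1\le t\le T+8n$, give page $p$
$$k_{pt}=\lceil(1-1/n)\,q\,x_{pt}\rceil+1$$
tokens in slot $t$. Then
$$\sum_pk_{pt}\le(1-1/n)q+2n\le\Big(1-\frac1{2n}\Big)q. \tag{7}$$
Deal the tokens of each page cyclically, in time order, into $q$ sequences.

Fix a request $\rho$ with page $p$ and release time $r$. For $t>r$, the numbers
$$u_t=(1-1/n)\,q\,y_{\rho t}+\frac q{8n^2}\mathbf 1[t\le r+8n]$$
satisfy $u_t\le k_{pt}$, $\sum_tu_t=q$ and $\sum_t(t-r)u_t\le q(f_\rho+8)$. Hence the first $q$ tokens of $p$ after $r$ have average distance at most $f_\rho+8$ from $r$. These tokens lie in different sequences. So the average of $d_S(r)$ over the $q$ sequences of $p$ is at most $f_\rho+8$.

**Repeated halving.** For $\ell=\log q,\dots,2,1$, each page has $2^\ell$ sequences at the start of round $\ell$. Merge them in pairs by multiset union. Then apply Lemma 5, with parameter $B\ell^2$, to the merged sequences of all pages together. Let $\operatorname{exc}_\ell$ be the excess function of this application. At the end, each page $p$ has one sequence $S_p$.

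The union of two sequences $S$ and $\tilde S$ satisfies $\bar d_{S\uplus\tilde S}\le(d_S+d_{\tilde S})/2$. So Lemma 5(a) gives
$$\mathbb E\,d_{S_p}(r)\le(f_\rho+8)\prod_{\ell\ge1}\Big(1+\frac{16}{B\ell^2}\Big)\le e^{27/B}(f_\rho+8). \tag{8}$$

When each page has $2^\ell$ sequences, define the load of an interval $I$ as $2^{-\ell}$ times the total number of tokens in $I$. Round $\ell$ adds exactly $2^{1-\ell}\operatorname{exc}_\ell(I)$ to the load. By (7),
$$\sum_p|S_p\cap I|\le\Big(1-\frac1{2n}\Big)|I|+\sum_\ell2^{1-\ell}\operatorname{exc}_\ell(I).$$

**The schedule.** Tentatively transmit each page $p$ at the tokens of $S_p$. In addition, cycle through all pages in the slots $2n,4n,6n,\dots$ up to time $T+H$. Output the FIFO schedule.

The additional transmissions number at most $|I|/(2n)+1$ in any interval $I$, so
$$N(I)-|I|\le1+\sum_\ell2^{1-\ell}\operatorname{exc}_\ell(I). \tag{9}$$
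They also include page $p$ within $H$ slots after $r$. Hence the first tentative transmission of $p$ after $r$ is in a slot $t$ with $t-r\le d_{S_p}(r)\le H$.

**The delay.** The slot $t$ is random and may be correlated with the backlog. We therefore use the deterministic set
$$P=\{r+\lceil(1+1/B)^j\rceil:\ j\ge0,\ (1+1/B)^j\le H\}.$$
It has at most $BL+1\le2BL$ members, and it contains some $z\le t$ with $t-z\le(t-r)/B$. Let $X$ be the maximum of $N(I)-|I|$ over intervals $I$ meeting $P$. By (9) and Lemma 5(b),
$$\mathbb EX\le1+\sum_\ell2^{1-\ell}O(B\ell^2L)=O(BL).$$

Suppose the transmission is performed in slot $t'$. Take $a$ as in (1), and put $a'=\min(a,z)$. Since $[a',t]$ contains $z$,
$$t'\le a-1+N([a',t])\le t+(a-a')+X\le t+(t-z)+X .$$
Thus $F_\rho\le(1+1/B)\,d_{S_p}(r)+X$. By (8),
$$\mathbb EF_\rho\le e^{28/B}(f_\rho+8)+O(BL)\le(1+\varepsilon)f_\rho+O(\varepsilon^{-1}\log n).\qquad∎$$

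## 5. Three permutations: proof of Theorem 3

The next lemma is in the spirit of Hoffman's tree example (see [14]). Applied to $\pm1$ values, it gives three permutations of logarithmic discrepancy, whose existence was first proved by Newman and Nikolov [15].

**Lemma 6.** Assign a real number $e_v$ to each node of a complete binary tree with $h$ levels. Then some prefix of its preorder, inorder or postorder has a sum of absolute value at least $\frac h4\min_v|e_v|$.

**Proof.** Walk down from the root until leaving the tree, turning left at $v$ if $e_v\ge0$ and right otherwise. Let $V_+$ and $V_-$ be the sets of visited nodes at which we turn left and right, respectively. Let $S$ be the union of the left subtrees of the nodes in $V_-$.

By induction on $h$, the set $S$ is a prefix of the postorder, $S\cup V_-$ is a prefix of the inorder, and $S\cup V_-\cup V_+$ is a prefix of the preorder. Their sums satisfy
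$$e(S\cup V_-\cup V_+)-2e(S\cup V_-)+e(S)=e(V_+)-e(V_-)\ge h\min_v|e_v| .\qquad∎$$

We reduce from *2-2 Set Splitting*. An instance has $N$ variables and a family of four-element sets of variables. The question is whether some $\pm1$ assignment sums to zero on every set. This problem is NP-hard [9], even when each variable lies in at most three sets [16, Lemma 3.2]. It was also the starting point for the discrepancy hardness results of [7].

### Construction

A *string* is an ordered list of distinct elements. Write $XY$ for concatenation. For strings of equal length, let $[X,Y,\dots]$ be their interleaving: the first element of each, then the second element of each, and so on.

Put $h=\lceil\log(12N)\rceil$ and $M=2^h-1$. For each variable $z$, create twelve disjoint groups of $M$ new elements:

* the nodes of a complete binary tree with $h$ levels, whose three traversal orders we denote by Pre, In and Post;
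* strings $A_2,\dots,A_6$;
* strings $\bar A_1,\dots,\bar A_6$.

We add a superscript $z$ when needed. The number of elements is $m=12NM$. It is even, polynomial in $N$, and at most $4^h$.

Each permutation is a concatenation of *pieces*, in any order. For each variable, we use the following pieces.

| Permutation | Pieces |
|---|---|
| $\pi_1$ | $[\mathrm{Pre},\bar A_1]$, and $[A_i,\bar A_i]$ for $2\le i\le6$ |
| $\pi_2$ | $[\mathrm{Post},\bar A_6]$, and $[A_{i+1},\bar A_i]$ for $1\le i\le5$ |
| $\pi_3$ | $[\mathrm{In},\bar A_1]$, and the *doubling piece* $[A_2A_3,\,[\bar A_2,\bar A_3]]$ |

It remains to place the strings with indices $4,5,6$ in $\pi_3$. Each variable assigns distinct indices from $\{4,5,6\}$ to the sets containing it. For a set $\{z_1,\dots,z_4\}$ with assigned indices $i_1,\dots,i_4$, add the pieces
$$[A^{z_1}_{i_1},\dots,A^{z_4}_{i_4}]\quad\text{and}\quad[\bar A^{z_1}_{i_1},\dots,\bar A^{z_4}_{i_4}].$$
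For each unused index $i\in\{4,5,6\}$ of a variable, add $[A_i,\bar A_i]$. Every element now occurs exactly once in each permutation.

### Completeness

Take a satisfying assignment. Color the tree and the strings $A_i$ of each variable with its value, and color its strings $\bar A_i$ with the opposite value. Every piece is a succession of pairs or quadruples with sum zero. So $\chi(V)=0$ and the discrepancy is at most $2$.

### Soundness

Suppose that $\chi$ has discrepancy $D\le h/1000$. Every prefix of a piece then has a sum of absolute value at most $2D$. For a string $X$, let $X(t)$ be the sum of the colors of its first $t$ elements. A piece $[X,Y]$ gives $|X(t)+Y(t)|\le2D$ for all $t$.

Fix a variable $z$, and put
$$R(t)=-\bar A_1(t),\qquad\theta_z=R(M)/M\in[-1,1].$$

*Step 1: all strings follow $R$.* In the chain $\bar A_1,A_2,\bar A_2,\dots,A_6,\bar A_6,\mathrm{Post}$, each of the eleven consecutive pairs forms a piece. Pre and In each form a piece with $\bar A_1$. Therefore
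$$\text{each of }A_i(t),\ -\bar A_i(t),\ \mathrm{Pre}(t),\ \mathrm{In}(t),\ \mathrm{Post}(t)\text{ is within }22D\text{ of }R(t). \tag{10}$$

*Step 2: $R$ is almost linear.* This is a finite version of Hyers's doubling argument [10]. For $0\le t\le M$, the first $4t$ elements of the doubling piece have sum $(A_2A_3)(2t)+\bar A_2(t)+\bar A_3(t)$. With (10), this gives
$$\begin{aligned}|R(2t)-2R(t)|&\le90D&&\text{if }2t\le M,\\ |R(M)+R(2t-M)-2R(t)|&\le90D&&\text{if }2t>M.\end{aligned}$$
Put $E(t)=R(t)-\theta_zt$, so that $E(M)=0$. In both cases, $|2E(t)-E(t')|\le90D$ for some $t'\in[0,M]$. Choosing $t$ to maximize $|E(t)|$ shows that $\max_t|E(t)|\le90D$.

*Step 3: $\theta_z$ is almost $\pm1$.* Put $e_v=\chi(v)-\theta_z$ on the tree of $z$, so that $|e_v|\ge1-|\theta_z|$. By Steps 1 and 2, every prefix of Pre, In or Post has an $e$-sum of absolute value at most $112D$. Lemma 6 gives
$$1-|\theta_z|\le448D/h .$$

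*Step 4: decoding.* Let $\sigma_z\in\{\pm1\}$ be a value nearest to $\theta_z$. For a set $C$ of the instance, the total sum of its first piece, together with (10), gives $M\,|\sum_{z\in C}\theta_z|\le90D$. Since $M\ge h$,
$$\Big|\sum_{z\in C}\sigma_z\Big|\le(90+4\cdot448)\frac Dh<2 .$$
The left side is an even integer, so it is zero. Thus $\sigma$ satisfies the instance.

If the instance is unsatisfiable, every coloring therefore has discrepancy greater than $h/1000\ge(\log m)/2000$. ∎

## 6. Proof of Theorem 2

The connection between permutations and broadcast scheduling is due to [3]. We prove the version that we need.

**Lemma 7.** From three permutations $\pi_1,\pi_2,\pi_3$ of a set $V$ of even size $m$, one can construct in polynomial time a broadcast instance with $n\le m^{22}$ pages such that:

**(i)** if some coloring with $\chi(V)=0$ has discrepancy at most $2$, then $\mathrm{OPT}\le5$;

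**(ii)** some coloring has discrepancy at most $720\cdot\mathrm{OPT}$.

**Proof.** Divide time into round 1, gap 1, round 2, gap 2, and so on up to round 7, gap 7. Each round has $m/2$ slots, and gap $j$ has $G_j=m^{3j}$ slots.

In each round, assign the elements of $V$ to its slots, two per slot. Use the orders $\pi_1,\pi_1,\pi_2,\pi_2,\pi_3,\pi_3,\pi_1$ in rounds $1,\dots,7$. Let $t_{v,j}$ be the slot of $v$ in round $j$, and put $\Gamma=G_7$. There are two kinds of pages.

* Each slot $t$ of gap $j$ has its own *filler page*. It receives $\Gamma/G_j$ requests at time $t-1$.
* Each $v\in V$ is an *element page*. For $1\le j\le6$, it receives $\Gamma/(mG_j)$ requests at time $t_{v,j}-1$. We call these round-$j$ requests.

There are at most $m^{22}$ pages, and the number of requests lies between $7\Gamma$ and $8\Gamma$.

*Proof of (i).* Tentatively transmit each filler page in its own slot. Tentatively transmit $v$ in slot $t_{v,j}$ whenever $\chi(v)=(-1)^j$. Throughout the rounds and gaps we have $|N([1,t])-t|\le1$. By (1), FIFO delays each transmission by at most $2$.

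A filler request then has flow time at most $3$. A round-$j$ request has flow time at most $G_j+m+2\le2G_j$. The total flow time is at most $21\Gamma+12\Gamma$, so the average is less than $5$.

*Proof of (ii).* Take an optimal schedule and put $D=16\cdot\mathrm{OPT}$. The total flow time is at most $D\Gamma/2$. We may assume $D\le m$, since every coloring has discrepancy at most $m$.

Call the filler page of slot $t$ *late* at time $z\ge t$ if it is not transmitted in $[t,z]$. The number of times at which it is late is less than the flow time of its requests. Each filler page of gaps $1,\dots,j$ has at least $\Gamma/G_j$ requests. So the flow times of these pages, counted once per page, sum to at most $DG_j/2$. Hence the second half of gap $j$ contains a slot $z_j$ at which at most $D$ filler pages are late.

The filler pages of slots in $[t,z_j]$ that are not late at $z_j$ occupy distinct slots of $[t,z_j]$. Therefore, for every $1\le t\le z_j$,
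$$\#\{\text{element transmissions in }[t,z_j]\}\le\#\{\text{round slots in }[t,z_j]\}+D. \tag{11}$$

Put $z_0=0$, and let $Y_j$ be the set of elements transmitted in $(z_{j-1},z_j]$. By (11), $|Y_j|\le m/2+D$.

A round-$j$ request has flow time at most $DmG_j/2\le G_{j+1}/2$, so it is served by time $z_{j+1}$. For $j\le6$ this gives $Y_j\cup Y_{j+1}=V$, and hence $|Y_j\cap Y_{j+1}|\le2D$.

Let $X_j=V\setminus Y_{j+1}$ for $1\le j\le6$. For $j\le5$, the set $X_{j+1}$ differs from $V\setminus X_j$ exactly on $Y_{j+1}\cap Y_{j+2}$, which has at most $2D$ elements. Color $X_1$ with $+1$ and its complement with $-1$. Then $X_j$ differs in at most $10D$ elements from the $+1$ class if $j$ is odd, and from the $-1$ class if $j$ is even.

Let $\Sigma$ be a suffix of $\pi_i$ of size $2u>0$, and let $j\in\{2i-1,2i\}$. Let $t$ be the first of the last $u$ slots of round $j$. Each element of $\Sigma\cap X_j$ is transmitted in $[t,z_{j+1}]$ to serve its round-$j$ requests, but is not transmitted in $(z_j,z_{j+1}]$. By (11), $|\Sigma\cap X_j|\le u+D$.

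Using both values of $j$, we see that each color occurs at most $u+11D$ times in $\Sigma$. So $|\chi(\Sigma)|\le22D$. This includes the case $\Sigma=V$. Every prefix therefore has a sum of absolute value at most $44D+1\le720\cdot\mathrm{OPT}$. ∎

**Proof of Theorem 2.** Apply Lemma 7 to the permutations of Theorem 3. In the first case $\mathrm{OPT}\le5$. In the second case
$$\mathrm{OPT}\ge\frac{\log m}{720\cdot2000}=\Omega(\log n).$$

For maximum weighted flow time, use the same instance. Give filler requests weight $1$ and round-$j$ requests weight $1/G_j$. The schedule in the proof of (i) has maximum weighted flow time at most $3$. Conversely, a schedule with maximum weighted flow time $\beta$ has total flow time at most $7\beta\Gamma+6\beta\Gamma$, and hence average flow time at most $2\beta$. So $\beta=\Omega(\log n)$ in the second case. ∎
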